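\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{\bf Definition}[section]
\newtheorem{lemma}{\bf Lemma}
\newtheorem{theorem}{\bf Theorem}
\newenvironment{proof}{\par\noindent{\em Proof.} }{\hfill$\square$\par\medskip}

\begin{document}
\title{Planarity in Almost Linear Time\\ and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Left-Right algorithm tests the planarity of a graph with $m$ edges in linear
time and linear memory. We show that, for every $\varepsilon>0$, a randomized
algorithm does so in time $O(m^{1+\varepsilon})$ with polylogarithmic memory. It
applies the Left-Right test to an equivalent graph of polylogarithmic size, reached
through a sequence of graphs which are never stored.
\end{abstract}

\section{Introduction}

Planarity has been decidable in linear time since the work of Hopcroft and Tarjan
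\cite{HT}. A particularly simple test comes from the criterion of de Fraysseix and
Rosenstiehl \cite{FR}. In the form given by de Fraysseix, Ossona de Mendez and
Rosenstiehl \cite{FOR}, it says that a graph is planar if and only if the back-edges
of a Tr\'emaux tree have a suitable bicoloration, called a strong $F$-coloring. Their
{\sc Left-Right} algorithm decides this in time $O(m)$, with $\Theta(m\log m)$ bits of
working memory.

Logarithmic memory is also enough, by results of Allender and Mahajan \cite{AM} and
Reingold \cite{Re} (see also \cite{DP}), but the running time is then a polynomial of
large degree. Little seems to be known between these two extremes. Outerplanarity can
be tested in linear time with $O(m)$ bits \cite{KM}. For planarity, time $O(m\log m)$
with $o(m\log m)$ bits was posed as a problem in \cite[Section 6.2]{Open}. We know of
no published test which runs in time close to linear with $m^{1-\Omega(1)}$ bits. We
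prove that both extremes can nearly be reached at once.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, the planarity of a graph with $m$ edges can be tested by a
randomized algorithm in time $O(m^{1+\varepsilon})$ with
$(\log m)^{O(1/\varepsilon^3)}$ bits of working memory. It can also be tested in time
$m\,2^{O(\log^{5/6}m)}$ with $2^{O(\log^{5/6}m)}$ bits. In both cases a non-planar
graph is always rejected, and a planar graph is accepted with probability at least
$1-1/m$.
\end{theorem}

The theorem concerns the test only. Unlike \cite{FOR}, we do not produce an
embedding, and we do not reach exactly linear time.

In Section~\ref{sec:tours} we contract a planar graph by a factor close to a parameter
$K$, so that one access to the contracted graph costs little more than $K$ accesses to
the original one. A cost of $K^2$ would lead to a quadratic algorithm. Simulating each
graph of a sequence on the previous one is the scheme of \cite{Re}. Locally computable
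partitions of planar graphs, at a polynomial loss or worse, go back to \cite{HKNO}. We
also borrow random landmarks from \cite{BKRU}, a counting argument from \cite{CN}, and
the separate treatment of small parts with at most two neighbors from \cite{HKM}.

Section~\ref{sec:planar} turns these contractions into a smaller graph which is planar
exactly when the original one is. It relies on the compressed certificates of
\cite{EGIS,GIS}, and on an operation which creates the small separators they need. The
algorithm is assembled in Section~\ref{sec:algo}.

As in \cite{FOR}, the input is a connected multigraph. It is given by adjacency arrays
with cross pointers, in the read-only memory of a word RAM.

\section{Tours and Contractions}
\label{sec:tours}

\begin{definition}
A {\em presented graph} is a connected multigraph $H$ with the following data. Each
edge consists of two twin {\em darts}; a loop may consist of a single dart. Darts and
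vertices have names of $O(\log m)$ bits. The darts at a vertex form a circular list,
unrelated to any embedding. One known edge is the {\em start edge}.

A {\em probe} at a dart returns its twin, its two neighbors in the list, and the names
of both ends of its edge.
\end{definition}

We write $|H|$ for the number of darts. The {\em degree} of a vertex is the length of
its list, and the {\em volume} of a set of vertices is the sum of their degrees. Edges
are ordered by the least name of their darts.

We fix $K=2^k$ and put $\lambda=2^{\sqrt k\log k}\log m$. We write $x\lesssim y$ for
$x\le\lambda^{O(1)}y$, with an absolute constant in the exponent. In this section $n$
is a known upper bound on $|H|$, with $K\le n\le 2m$.

A {\em hash function} maps names uniformly to $\{1/K,2/K,\dots,1\}$. Each one is drawn
afresh from an $O(\log m)$-wise independent family, and is stored in $O(\log^2m)$
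bits. We use the Chernoff bounds of \cite{SSS} in the following form. Consider events
depending on the values at distinct names, whose probabilities sum to $p$. With high
probability, at most $2p+O(\log m)$ of them occur, and at least one occurs if $p$
exceeds a large multiple of $\log m$. Here the probability of failure is $m^{-C}$, with
$C$ as large as we wish.

\medskip\noindent{\bf Convention.} All our constructions are defined for every graph
and for all hash functions, and their qualitative properties always hold. {\em Bounds}
on sizes, degrees and numbers of probes are assumed or claimed only for planar graphs,
and with high probability.

\begin{definition}
Let $F$ be a spanning forest of $H$. The successor of a dart $d$ is the dart following
$d$ in its list if $d\notin F$, and the dart following the twin of $d$ if $d\in F$.
This arranges all the darts at the vertices of a tree of $F$ in one circular sequence,
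the {\em tour} of the tree.
\end{definition}

A tour can be followed in either direction if we know which of the darts met belong to
$F$.

\begin{definition}
A {\em tower} is a sequence $F_1\subseteq\dots\subseteq F_k$ of spanning forests, each
tree having a distinguished vertex called its {\em center}, such that for some
$a\lesssim1$ and all $i$:
\begin{itemize}
\item[\rm(T1)] $F_i$ has at most $an/2^i$ trees;
\item[\rm(T2)] every edge of $F_k\setminus F_i$ is the least edge between the two trees
of $F_i$ that it joins;
\item[\rm(T3)] given a dart, $a2^i$ probes suffice to tell whether it is in $F_i$ and to
reach a dart at the center of its tree.
\end{itemize}
\end{definition}

Following a tour by means of (T3) would cost $a2^i$ probes per dart. The next lemma
avoids this loss.

\begin{lemma}\label{lem:marks}
For every tower there are sets of edges $M_1\supseteq\dots\supseteq M_k$, called
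{\em marks}, such that:
\begin{itemize}
\item[\rm(M1)] $M_i$ contains the start edge and the least edge between any two adjacent
trees of $F_i$;
\item[\rm(M2)] $|M_i|\lesssim n/2^i$;
\item[\rm(M3)] from any dart, its tour in $F_i$ can be followed in either direction, up
to the next dart of $M_i$, with $\lesssim2^i$ probes.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $a\ge1$. Let $g=\lceil\sqrt k\rceil$ and
$b_i=a2^g(2ck)^{\lceil i/g\rceil}$, where $c$ is a large constant. Then
$b_i\lesssim1$. Each edge goes through stages $1,\dots,k$ until it is {\em settled}.
Let $A_i$ be the set of the edges still unsettled after stage $i$, with $A_i=E(H)$ for
$i\le0$.

To {\em inspect} a dart at stage $i$, run stages $1,\dots,i-g$ on its edge. If the edge
is still unsettled, apply (T3) for $F_i$ to both its darts. Stage $i$ for an edge
$e\in A_{i-1}$ is as follows.
\begin{itemize}
\item Apply (T3) to both darts of $e$. If they lie in the same tree, settle $e$ and
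record whether $e\in F_i$.
\item Otherwise, scan the tours of $F_i$ from both darts of $e$, in both directions,
inspecting every dart. Interrupt each of the four scans after $b_i2^i$ probes. If one
of them finds a smaller edge of $A_{i-g}$ joining the same two trees, settle $e$ and
record that it is not in the forest.
\end{itemize}
The record remains valid for $F_{i+1},\dots,F_k$: in the first case because forests
are acyclic, in the second by (T2). Hence an inspection tells whether a dart is in
$F_i$, and the scans can be carried out. Stage $i$ costs at most $7b_i2^i$ probes. The
least edge between two trees of $F_i$ is also least between its trees of $F_j$ for
$j\le i$, so it belongs to $A_i$.

We prove by induction that $|A_i|\le4an/2^i$. This is clear for $i\le0$. Inspecting
every dart once at stage $i$ costs
\[
W\le O(n)+\sum_{j=1}^{i-g}14|A_{j-1}|b_j2^j+4|A_{i-g}|a2^i
=O\bigl(an(kb_{i-g}+a2^g)\bigr)
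\]
probes. Thus $6W\le anb_i$ if $c$ is large. Let $W(C)$ be the part of $W$ spent on the
tour of a tree $C$.

Suppose that $p\ge2$ edges of $A_i$ join the trees $C$ and $D$. Their darts cut the
tour of $C$ into $p$ stretches. Inspecting a stretch, both ends included, costs more
than $b_i2^i$ probes, for otherwise the larger of its two end edges would have been
settled. The same holds for $D$. So in all cases
\[
p\le1+\frac{2\min(W(C),W(D))}{b_i2^i}.
\]
The pairs of adjacent trees form a simple planar graph, which has an orientation with
outdegrees at most $3$. Summing over its edges, we get
$|A_i|\le3an/2^i+6W/(b_i2^i)\le4an/2^i$.

Let $\delta(e)$ be the stage at which $e$ is settled, or $k+1$ if there is none. Draw a
hash function $u$. Let $M_i$ consist of the start edge and of the edges with
$u(e)\le2^{\delta(e)-i}$. As $A_i\subseteq M_i$, (M1) holds. The expected size of $M_i$
is at most
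\[
1+|A_i|+\sum_{j=1}^{i}|A_{j-1}|2^{j-i}\lesssim n/2^i,
\]
which gives (M2).

Running stages $1,\dots,i$ on $e$ costs $\lesssim2^{\min(\delta(e),i)}$ probes, and
tells whether $e\in M_i$ and whether $e\in F_i$. With high probability, the sum of
$2^{\delta(e)-i}$ along any stretch of a tour without marks is $O(\log m)$. This gives
(M3).
\end{proof}

Some vertices will have to be kept out of the contraction.

\begin{definition}
Let $X$ be a set of at most $n/K$ {\em frozen} vertices, which the probes identify as
such. An {\em island} is a component of $H-X$ of volume at most $K$ with one or two
neighbors in $X$. An {\em absorption rule} assigns each island to one of its neighbors,
or refuses it. The decision depends only on the answers to the probes at the darts of
the island, and at most $3|X|$ islands are refused.
\end{definition}

\begin{lemma}\label{lem:step}
Given $X$ and an absorption rule, there are a spanning forest $F$ with centers and a
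presented graph $H'$ with the following properties.
\begin{enumerate}
\item[\rm(i)] The vertices of $H'$ are the trees of $F$, named after their centers. The
edges of $H'$ are edges of $H$, listed in the order of the tours. Two trees adjacent in
$H$ are adjacent in $H'$.
\item[\rm(ii)] A tree either consists of a frozen vertex, which is its center, and of the
islands assigned to it, or has no frozen vertex. In the second case its volume is
$\lesssim KD$, where $D$ is the largest degree outside $X$.
\item[\rm(iii)] $|H'|\lesssim n/K$, and a probe of $H'$ costs $\lesssim K$ probes of $H$.
It probes all the darts of the tour up to the next dart of $H'$, and reaches darts at
the centers of both ends.
\end{enumerate}
\end{lemma}

\begin{proof}
We build two towers. The trees of the first one may be huge, and its marks serve to cut
them. At scale $i$, a component of $H-X$ is {\em small} if its volume is at most $2^i$,
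and {\em large} otherwise. This is tested with $O(2^i)$ probes.

\smallskip{\em The first tower.} Draw a hash function. A vertex outside $X$ is a
{\em root} at scale $i$ if one of its darts has value at most $2^{-i}$. In a large
component, $F_i$ is the minimum spanning tree of the graph obtained by identifying its
roots. The roots are the centers. In a small component, $F_i$ is the minimum spanning
tree of the component. If this component is an island assigned to a vertex $v$, we add
its least edge to $v$. Frozen vertices are centers, and any remaining tree is centered
at its least vertex.

Identifying fewer vertices can only add edges to a minimum spanning tree, so the
forests increase. An edge of the minimum spanning tree is least between any two disjoint
subtrees that it joins. As distinct islands are not adjacent, (T2) follows.

There are $\lesssim n/2^i$ roots and at most $n/2^i$ large components. By Euler's
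formula, at most $2|X|$ components have three neighbors or more. With the bound on
refused islands, this gives (T1).

For (T3), a small component is read entirely. In a large one, run Prim's algorithm from
the given vertex, reading the list of each vertex reached. Stop at the first dart of
value at most $2^{-i}$, or when the component is exhausted. The order of reading does
not depend on the hash function, so $O(2^i\log m)$ darts are read. By the cut property
the search uses only edges of $F_i$, and it finds the path to the center. An edge of the
component is therefore in $F_i$ if and only if the search from one of its ends uses it.

\smallskip{\em The second tower.} Let $M_i$ be the marks given by
Lemma~\ref{lem:marks}. Consider a tree of $F_i$ in a large component. A vertex is
{\em marked} if it carries a dart of $M_i$; there is at least one, by (M1). An edge of
the tree is {\em main} if there are marked vertices on both its sides. A {\em knot} is a
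vertex which is marked or has at least three main edges. Let $F_i'$ be obtained from
$F_i$ by removing, in all these trees, the main edges incident to knots. The main edges
form a forest with marked leaves, so $O(|M_i|)$ edges are removed, and (T1) holds.

We have $M_{i+1}\subseteq M_i$, and $F_{i+1}\setminus F_i\subseteq M_i$ by (T2) and
(M1). Hence a path of $F_{i+1}$ leading to a vertex marked at scale $i+1$ begins with a
path of $F_i$ leading to a vertex marked at scale $i$. So a knot at scale $i+1$ is a
knot at scale $i$, and an edge of $F_i$ which is main at scale $i+1$ is main at scale
$i$. Thus $F_i'\subseteq F_{i+1}'$, and (T2) holds as before.

To check (T3), cut the tours of $F_i$ into {\em segments}, just before each dart of
$M_i$. A segment can be read with $\lesssim2^i$ probes. An edge of $F_i$ is main if and
only if its darts lie in different segments. Given a dart at a vertex $x$, read its
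segment. The edges of $F_i$ met once form a path between marked vertices, and $x$ is
joined to a vertex $v$ of this path by edges which are not main.

Following the tour from a dart at $v$ up to the next mark reveals either a mark at $v$ or
the next main edge in the list of $v$. Three such walks, each starting after the main
edge just found, decide whether $v$ is a knot. If so, $v$ is the center of the tree of
$x$ in $F_i'$. If not, $v$ lies inside a path of main edges between two consecutive
knots. Exactly two segments visit $v$, and the edges of $F_i$ with one dart in each of
them form this path. These two segments contain all the darts of the tree of $x$, and we
take its least vertex as center. Finally, an edge of $F_i$ is in $F_i'$ if and only if
its ends have the same center.

\smallskip{\em The contracted graph.} Apply Lemma~\ref{lem:marks} to the second tower.
Let $F=F_k'$, and let the marks at scale $k$ be the edges of $H'$. Then (i) and (iii)
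follow from (M1)--(M3) and (T3). In a large component, the darts of a tree of $F$ lie in
at most $\deg v$ segments, with $v$ as above, and each segment has $\lesssim K$ darts.
This proves (ii).
\end{proof}

\section{Contractions and Planarity}
\label{sec:planar}

Let $\mu=\lambda^{O(1)}$, $\mu\ge2$, bound the factors hidden in Lemma~\ref{lem:step}.
Let $r$ be an integer such that
\begin{equation}\label{eq:mu}
\mu^r\le K.
\end{equation}
Let $\Gamma$ be a presented graph with $|\Gamma|\le n$ and $K^{r^2}\le n\le2m$. We first
contract $\Gamma$ by a factor close to $K^{r^2}$, while most degrees stay below
$K^{O(r)}$. Any polynomial in these degrees will then be a small loss.

Put $H_0=\Gamma$ and $n_j=n(\mu/K)^j$. For $0\le j<r^2$, step $j$ produces $H_{j+1}$
from $H_j$ by Lemma~\ref{lem:step}, with the bound $n_j$. The steps are grouped into $r$
{\em rounds} of $r$ steps. Write $j=sr+t$ with $0\le t<r$. Every vertex of $H_j$ bears
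the name of a vertex of $H_{sr}$. We freeze it if the latter has degree more than
$K^{t+1}$ in $H_{sr}$. At most $n_{sr}/K^{t+1}\le n_j/K$ vertices are frozen, as
required.

\begin{definition}
A vertex of $H_j$ is a {\em hub} if it was frozen at every step before step $j$, and a
{\em cell} otherwise. In particular all the vertices of $H_0$ are hubs. A {\em crumb} is
an island assigned to a hub. We denote by $\Gamma_j$ the simple graph obtained from
$\Gamma$ by contracting into its hub every crumb of the steps before step $j$.
\end{definition}

Probes pass on the bit telling whether a vertex is a hub. We identify the vertices of
$\Gamma_j$ with the vertices of $\Gamma$ lying in no crumb. The vertices of $H_j$
partition $\Gamma_j$ into connected sets, with the same adjacencies, and the hubs are
single vertices of $\Gamma_j$.

The absorption rule of step $j$ is the following. If an island $Z$ is adjacent to a
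cell, it is assigned to the least such cell. Otherwise its neighbors are hubs $h\le h'$,
possibly equal. Then $Z$ is assigned to $h$ if $\Gamma_j[Z\cup\{h,h'\}]+hh'$ is planar,
and is refused if not.

\begin{lemma}\label{lem:cells}
This is an absorption rule. Moreover $H=H_{r^2}$ and $\Gamma^*=\Gamma_{r^2}$ satisfy:
\begin{enumerate}
\item[\rm(i)] $\Gamma^*$ is planar if and only if $\Gamma$ is;
\item[\rm(ii)] $|H|\le nK^{r-r^2}$, and a probe of $H$ costs $K^{r^2+O(r)}$ probes of
$\Gamma$;
\item[\rm(iii)] every cell of $H$ has degree $K^{O(r)}$;
\item[\rm(iv)] $K^{O(r)}$ probes of $H$ yield all the edges of $\Gamma^*$ meeting a given
cell, and the vertices of $H$ containing their ends.
\end{enumerate}
\end{lemma}

\begin{proof}
The graph $\Gamma_{j+1}$ arises from $\Gamma_j$ by deleting each new crumb and joining
its hubs. It is a minor of $\Gamma_j$. Conversely, $\Gamma_j$ is a subgraph of a graph
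obtained by gluing planar graphs to $\Gamma_{j+1}$ along vertices or edges. This proves
(i). If $\Gamma$ is planar, a refused island has two distinct hubs, and no other island
joins these two hubs. So at most $3|X|$ islands are refused.

By induction on $j$, two vertices of $\Gamma_j$ are adjacent if and only if they name two
adjacent hubs of some $H_i$ with $0\le i\le j$. Let a probe of $H_j$ report the probes of
$H_{j-1},\dots,H_0$ made for it along the tours. By Lemma~\ref{lem:step}(iii), probing
all the darts of a set $Z$ of vertices of $H_j$ reveals all the darts of all the $H_i$
inside $Z$. It thus gives the vertices of $\Gamma_j$ in $Z$ and their possible neighbors.
We still have to discard the possible neighbors lying in crumbs outside $Z$. In a hub,
only the vertex which names it lies in no crumb. Hence the rule can be evaluated from the
probes at the island. Likewise (iv) follows from (iii), by reading the given cell and the
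adjacent cells.

The bound on $|H|$ follows from (\ref{eq:mu}). Let $q_t$ be the cost of a probe of
$H_{sr+t}$, counted in probes of $H_{sr}$. Such a probe reaches darts of $H_{sr}$ at the
vertices naming both ends. To know whether these ends are frozen, we follow their lists
directly in $H_{sr}$. Hence $q_0=1$ and $q_{t+1}\le\mu K(q_t+3K^{t+1})$, so that
\[
q_r\le(3r+1)K(\mu K)^r=K^{r+O(1)}.
\]
Multiplying over the $r$ rounds gives (ii).

The vertices of degree more than $K^r$ at the start of a round stay frozen during the
round. At each step, the largest degree of the other vertices is multiplied by at most
$\mu K$. This follows from Lemma~\ref{lem:step}(ii), since a frozen vertex of degree $d$
absorbs at most $d$ islands. So a vertex formed from vertices which are not frozen has
degree at most $D=K^r(\mu K)^r$. A cell of $H$ was formed in this way at some step, and
has been frozen ever since. While it is frozen its number of neighbors does not increase,
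because an absorbed island has at most one other neighbor. It therefore absorbs at most
$D$ islands per step, and its final degree is at most $D(1+r^2K)=K^{O(r)}$.
\end{proof}

A cell has few neighbors, but many disjoint paths may run through it from one neighbor
to another. We now remove this obstacle.

Let $C$ be a connected set of vertices of a graph. Suppose that the edges leaving $C$ end
in $d$ disjoint connected sets outside $C$. The {\em color} of such an edge is the set in
which it ends. Let $C^\circ$ consist of the subgraph induced by $C$, of the leaving
edges, and of one vertex for each color, called a {\em terminal}.

\begin{lemma}\label{lem:split}
From $C^\circ$ one can compute in polynomial time a connected graph $\widehat C$, with the
same leaving edges, and a non-empty set $Y_C$ of $O(d^3+1)$ of its vertices, such that:
\begin{enumerate}
\item[\rm(i)] replacing $C$ by $\widehat C$ does not change whether the graph is planar;
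\item[\rm(ii)] each component of $\widehat C-Y_C$ carries leaving edges of at most one
color.
\end{enumerate}
\end{lemma}

\begin{proof}
If $C^\circ$ is not planar, neither is the graph. We then take $\widehat C=K_5$, attach
all the leaving edges to one vertex, and let this vertex form $Y_C$. Otherwise we put an
arbitrary vertex of $C$ in $Y_C$ and treat the terminals one after the other.

\smallskip{\em Gaps and runs.} Let $t$ be the current terminal. The graph $B=C^\circ-t$ is
connected, and no terminal is a cut vertex of it. Let $\beta$ be one of the fewer than $d$
blocks of $B$ containing a terminal. An edge at a vertex $x$ of $\beta$ is {\em outer} if
it begins a path of $C^\circ$ from $x$ to $t$ avoiding $\beta-x$. Let $A$ be the set of
the vertices of $\beta$ with an outer edge; it contains no terminal. A vertex of $\beta$
is {\em special} if its component in $B-E(\beta)$ contains a terminal. Fewer than $d$
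vertices are special.

If $|A|\le2$ we put $A$ in $Y_C$. Otherwise we use a fact familiar from the vertex
addition tests \cite{BL}. If at least three vertices of a $2$-connected graph lie on a
common face in some embedding, then their circular order on a common face is the same in
all embeddings, up to reversal. Indeed the first facial cycle, together with a new vertex
joined to them, is a subdivided wheel.

The set $A$ lies on the face of $\beta$ containing $t$, so it has such an order. A pair of
consecutive vertices of $A$ is a {\em gap}. Let $z\notin A$ be special. Applying the fact
to $A\cup\{z\}$, we see that $z$ can occur in at most one gap of a face containing $A$. We
find this gap by embedding $\beta$ with a new vertex joined to $A\cup\{z\}$. We call
{\em open} the gaps so obtained, the gaps with a special end, and one arbitrary gap. The
open gaps cut the circular order of $A$ into $O(d)$ {\em runs}.

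\smallskip{\em The operation.} Put the ends of every run in $Y_C$. For every run
$x_1,\dots,x_q$ with $q\ge3$, do the following:
\begin{itemize}
\item add a new path $x_1,x_2',\dots,x_{q-1}',x_q$;
\item move the outer edges of $x_i$ to $x_i'$, for $1<i<q$;
\item add a vertex $y$ adjacent to all the $x_i$ and all the $x_i'$, and put it in $Y_C$.
\end{itemize}
This is done in all the blocks $\beta$. Behind the moved edges lie components of $B-x_i$
without terminals. We call their union with the $x_i'$ the {\em moved part} of the run.
In particular, the operations in different blocks do not interfere.

\smallskip{\em Planarity.} Take an embedding of the old graph, and contract a spanning tree
of each color. Let $f$ be the face of $\beta$ containing $t$. It is bounded by a cycle, and
contains all the outer edges. The boundary path $x_1\dots x_q$ of a run uses no open gap.
So it has no special vertex, and lies in $C$. Any other edge leaving this path into $f$
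leads to a part of $C$ attached to the rest of the graph at a single vertex, and such parts
can be drawn arbitrarily small. Draw the new path just inside $f$, along the old one, let
it take over the outer edges, and put $y$ between the two paths. Nothing changes near the
terminals, so the contractions can be undone. The new graph is planar.

Conversely, take an embedding of the new graph. As just seen, $\beta$ has a path inside
$C$ through $x_1,\dots,x_q$, in this order. With the new path and $y$ it forms a subdivided
wheel. Up to reversal, the circular order at $y$ is thus
$x_1,\dots,x_q,x_{q-1}',\dots,x_2'$. We may therefore replace $y$ by non-crossing edges
$x_ix_i'$. Contracting them and deleting the edges of the new path undoes the operation.
This proves (i).

\smallskip{\em Separation.} A moved part carries only the color $t$, and is cut off from the
rest of the new $C$ by $x_1,x_q,y$. Suppose that a path avoiding $Y_C$ links a leaving edge
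of color $t$ to one of another color $t'$. It avoids the moved parts, so it gives a path of
$C^\circ$ from $t$ to $t'$. This path enters the block of $t'$ by an outer edge. But every
outer edge has been moved or ends in $Y_C$, a contradiction.

The treatment of later terminals preserves this separation, since a path avoiding the
enlarged set $Y_C$ either lies in a moved part or existed before. Each terminal adds
$O(d^2)$ vertices to $Y_C$. As $|A|$ is at most the number of edges of color $t$, the size
of $\widehat C$ stays polynomial.
\end{proof}

We use the following result of Galil, Italiano and Sarnak \cite{GIS} and Eppstein, Galil,
Italiano and Spencer \cite{EGIS}.

\begin{lemma}\label{lem:cert}
Given a planar graph $P$ and $S\subseteq V(P)$, one can compute in linear time a planar
graph $P'$ of size $O(|S|)$, with $S\subseteq V(P')$, such that the following holds. For
every graph $J$ meeting $P$ and $P'$ only in vertices of $S$, the graph $P\cup J$ is planar
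if and only if $P'\cup J$ is. (These graphs need not be connected.)
\end{lemma}

We call $P'$ a {\em certificate} of $P$, and discard its components which miss $S$. Two
vertices $x,y\in S$ are connected in $P'$ if and only if they are connected in $P$: take for
$J$ a copy of $K_5-xy$. If $P$ is not planar, its certificate is by definition the complete
graph on $S$ and five new vertices.

\begin{theorem}\label{thm:kernel}
There is an absolute constant $c$ with the following property. For $\Gamma$ as above, there
is a presented graph $\Gamma'$ such that the following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $\Gamma$ is planar,
\item[\rm(ii)] $\Gamma'$ is planar,
\item[\rm(iii)] $\Gamma'$, with its loops removed, admits a strong $F$-coloring.
\end{enumerate}
Moreover $|\Gamma'|\le nK^{-r^2+cr}$, and a probe of $\Gamma'$ costs at most $K^{r^2+cr}$
probes of $\Gamma$, together with $K^{O(r^2)}$ time and memory.
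\end{theorem}

\begin{proof}
In $\Gamma^*$, replace every cell $C$ of $H$ by $\widehat C$, the colors being the adjacent
cells and hubs. We sort the data of $C^\circ$ by names, so that $\widehat C$ is the same each
time it is computed. Each $\widehat C$ is connected and keeps the leaving edges. Hence
Lemma~\ref{lem:split} applies to the cells one after the other, and the resulting graph is
planar if and only if $\Gamma$ is.

Let $Y$ consist of the hubs and of the sets $Y_C$. We divide the edges which do not join two
hubs into {\em pieces}. For adjacent vertices $C,D$ of $H$, not both hubs, the piece $P_{CD}$
contains the edges between them. It also contains the edges meeting a component of
$\widehat C-Y_C$ of color $D$, or a component of $\widehat D-Y_D$ of color $C$; a hub has no
such components. The piece $P_C$ contains the remaining edges of $\widehat C$. By
Lemma~\ref{lem:split}(ii), distinct pieces share only vertices of $Y$. Each piece contains
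$K^{O(r)}$ vertices of $Y$.

Replace each piece by its certificate with respect to these vertices, and join the hubs to
each other by their edges in $H$. Up to the loops added below, this is $\Gamma'$. It is
connected, and (i) is equivalent to (ii) by Lemma~\ref{lem:cert}. The equivalence of (ii) and
(iii) is \cite[Theorem 2]{FOR}.

It remains to present $\Gamma'$. A piece is named by its least dart in $H$, that is, the least
dart between $C$ and $D$ for $P_{CD}$ and the least dart at $C$ for $P_C$, with one bit for its
type. The new darts and vertices are named by a piece or a cell, and an index. By
Lemma~\ref{lem:cells}, all the certificates involving a given cell can be computed with
$K^{O(r)}$ probes of $H$. This gives the whole list of any vertex which is not a hub.

A hub $h$ keeps its list of $H$, in which each dart leading to a cell becomes a loop with a
single dart. After the dart of the least edge of $H$ between $h$ and a cell $C$, we insert the
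darts at $h$ of the certificate of $P_{Ch}$. Moving one position along this list also costs
$K^{O(r)}$ probes of $H$. The start edge is any edge found from the start edge of $H$; if
$\Gamma'$ has no edge, we give it a loop.

Thus $|\Gamma'|\le K^{O(r)}|H|$, and Lemma~\ref{lem:cells}(ii) gives the bounds on size and
probes. All the other work is polynomial in the number of probes and in $\log m\le K$.
\end{proof}

\section{The Planarity Testing Algorithm}
\label{sec:algo}

\subsection{Outline}

Let $G$ be the input graph. Choose $r>2c$ and $k$ satisfying (\ref{eq:mu}). Put
\[
m_\ell=2mK^{-\ell(r^2-cr)},
\]
and let $L$ be the least index with $m_L<K^{r^2}$. Let $G_0=G$. For $\ell<L$, let $G_{\ell+1}$
be the graph obtained from $G_\ell$ by Theorem~\ref{thm:kernel}, with $n=m_\ell$. The algorithm
is the following.

\begin{itemize}
\item Draw the $3r^2L$ hash functions, and compute the start edges of $G_1,\dots,G_L$.
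\item Explore $G_L$ from its start edge and store it. Each probe of $G_{\ell+1}$ is answered by
probing $G_\ell$, and the memory it used is then released.
\item Remove the loops of $G_L$, run the {\sc Left-Right} test on it, and return the answer.
\end{itemize}
If at any moment the time or the memory exceeds the bound found below for planar graphs, the
algorithm stops and rejects $G$.

\subsection{Correctness and Complexity}

\noindent{\em Proof of Theorem~\ref{thm:main}.}
Whatever the hash functions are, $G_L$ is connected, and it is planar if and only if $G$ is. So
a non-planar graph is never accepted.

Let $G$ be planar. Each hash function is independent of the graph, and of the tower, on which it
is used. Our bounds depend on polynomially many events of high probability, so they all hold with
probability at least $1-1/m$. Then $|G_\ell|\le m_\ell$ for all $\ell$. The time $t_\ell$ of a
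probe of $G_\ell$ satisfies
\[
t_0=O(1),\qquad t_{\ell+1}\le K^{r^2+cr}\,t_\ell+K^{O(r^2)}.
\]
By the choice of $L$ we have $K^{L(r^2-cr)}\le2m$. Fewer than $K^{r^2}$ darts of $G_L$ are
probed, so the total time is at most
\[
K^{O(r^2)}\,(2m)^{(r+c)/(r-c)}=K^{O(r^2)}\,m^{1+O(1/r)}.
\]
Each reduction adds $O(r^2k)$ bits to the names, which therefore keep $O(\log m)$ bits. At any
moment, at most one probe of each $G_\ell$ is in progress. As $L=O(\log m)$, the memory is
$K^{O(r^2)}$ bits, hash functions included.

Condition (\ref{eq:mu}) holds as soon as $k$ exceeds a constant multiple of
$r(\sqrt k\log k+\log\log m)$. For the first statement, take $r=\Theta(1/\varepsilon)$ and
$k=\Theta(r\log\log m)$, with large enough constants. For the second, take
$r=\lceil\log^{1/6}m\rceil$ and $k=\lceil\log^{1/2}m\rceil$. Both choices satisfy the condition
when $m$ is large, and smaller graphs are tested directly.\hfill$\square$

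\subsection{Example}

Let $G$ be a wheel with more than $K$ spokes, listed in an arbitrary order at its middle vertex
$h$. At the first step $h$ is frozen, and the other trees are arcs of the rim. Consecutive darts
at $h$ may lead to unrelated arcs, so the scans of Lemma~\ref{lem:marks} may find nothing on the
side of $h$. On the side of the rim they meet other spokes of the same arc. Most spokes are thus
settled at an early stage, and the list of $h$ can be followed cheaply. This is why every edge is
scanned from both its ends.

\end{document}
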